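# Non-diverging geodesic rays in manifolds of bounded curvature without conjugate points

Claude

*Autonomous unpublished manuscript*

**Abstract.** A complete simply connected manifold without conjugate points has the divergence property if the distance between any two geodesic rays with a common origin tends to infinity. Surfaces with curvature bounded below have this property. In higher dimension the question has been open since a gap was found in Green's proof of 1956. We show that the answer is negative in every dimension $n\ge4$, even if the sectional curvature lies in $[-1,\delta]$ with $\delta>0$ arbitrarily small. The Riccati equations along the geodesics of the example undergo a sequence of fast transitions, whose effect is determined from a piecewise constant limit problem.

## 1. Introduction

In a complete simply connected Riemannian manifold without conjugate points, two distinct geodesics issued from one point never meet again. The manifold has the *divergence property* if any two such unit speed geodesics satisfy
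$$\lim_{s\to\infty}d(\gamma_1(s),\gamma_2(s))=\infty. \tag{1.1}$$
This property is used to identify the directions at a point with points at infinity. It is a standing hypothesis in the study of visibility ([6], [17]), of stability ([16]) and of measures of maximal entropy ([4], [13]).

Green proved (1.1) for surfaces with curvature bounded below [10], and then stated it in all dimensions under the same bound [11]. Eberlein observed that the argument is incomplete in dimension greater than two (see [6], [8], [17]). The property has since been established under additional assumptions: no focal points [9], bounded asymptote [8], or continuous Green bundles (see [7], [17]). The general question has remained open; see [3], and [4, Remark 2.7] for covers of closed manifolds. The examples of [1] and [2] show that other features of nonpositive curvature can be lost, but they are surfaces and satisfy (1.1).

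In this paper we show that Green's statement is false. For each $n\ge4$ and $\delta>0$, Theorem 5.1 provides a complete metric on $\mathbb R^n$ without conjugate points and with sectional curvature in $[-1,\delta]$. Two of its rays start at the same point and return to distance at most $2$ at arbitrarily large times. Since (1.1) holds in nonpositive curvature, the upper bound $\delta$ cannot be replaced by $0$. We make no claim about dimension three or about covers of closed manifolds.

The method has a parallel in the analysis of critical transitions by Longo, Núñez and Obaya [14]. They attach to a concave quadratic scalar equation a bifurcation value $\lambda^*$, whose sign decides whether bounded solutions exist. Monotone transitions move $\lambda^*$ in a known direction. A fast transition is compared with a jump, and a strict inequality at the jump decides the outcome for all large rates. A similar pattern appears here in the Riccati equations along geodesics, for which $\lambda^*\le0$ means absence of conjugate points. Our equations are matrix valued, and the estimates must hold for all geodesics at once, so we prove them directly.

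The geometric idea is as follows. In a surface $dt^2+B(t)^2dw^2$, two rays come close when they cross a neck where $B=1$. But rays with a common origin have different momenta $B^2w'$, so each neck increases their separation in $w$ by a definite amount. We remove the momentum just before each neck, store it in two additional coordinates, and return it just after the neck. This is done by two thin layers whose strength is essentially the distance to a helix. The two rays lie one turn apart on the helix, so their additional coordinates agree at the neck. The distance to a helix is not convex. However, screw symmetry makes the main defects of the two layers cancel, and the geodesics for which this cancellation fails are driven into a convex exterior region.

Shielding positive curvature by such a region goes back to Gulliver [12]. The use of a long curve with nearby ends was suggested by Mather's examples of Aubry sets [15].

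The paper is organized as follows. Section 2 collects general facts about the metrics that we use. Section 3 studies the limit transition and constructs the metric and the rays. Section 4 proves that there are no conjugate points, and Section 5 contains the main theorem. The most technical estimate is postponed to Appendix A.

## 2. General results on Riccati equations along geodesics

### 2.1. The bifurcation value

Let $\gamma$ be a unit speed geodesic of a complete manifold, and let $\mathcal R(s)Y:=R(Y,\gamma')\gamma'$. For compactly supported, piecewise smooth normal fields $Y$ along $\gamma$, set
$$I(Y):=\int_{\mathbb R}\big(|\nabla_sY|^2-\langle\mathcal RY,Y\rangle\big)\,ds,\qquad \lambda^*(\gamma):=-\inf_{Y\ne0}\frac{I(Y)}{\int|Y|^2\,ds}.$$
By the Morse index theorem [5, Chapter 11], $\gamma$ has no conjugate points if and only if $\lambda^*(\gamma)\le0$. This condition is closed with respect to the initial vector of $\gamma$.

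If $\mathcal R$ is bounded, $\lambda^*(\gamma)$ is the least $\lambda$ for which $A'=-A^2-\mathcal R(s)+\lambda\,\mathrm{Id}$ has a bounded symmetric solution. For surfaces it is the bifurcation value of [14, Section 2]. We will only use its expression in terms of $I$.

### 2.2. Curvature and second variation

On $\mathbb R\times\mathbb C\times\mathbb R$, with coordinates $(t,u,w)$, consider smooth metrics
$$g=h(t,u,w)^2dt^2+|du|^2+B(t)^2dw^2,\qquad h\ge\tfrac12,\quad B\ge1. \tag{2.1}$$
They dominate a multiple of the Euclidean metric, so they are complete. The sets $\{t=\text{const}\}$ are the *slices*. We identify $\mathbb C$ with the Euclidean plane. The symbols $dh$ and $d^2h$ refer to the variables $(u,w)$ only.

Along a curve, dots denote $d/dt$ and primes denote derivatives with respect to the arc length $s$. With $a:=ht'$, the geodesic equations are
$$u''=\frac{a^2}{h}\nabla_uh,\qquad (B^2w')'=\frac{a^2}{h}h_w,\qquad (ha)'=\frac{a^2}{h}h_t+B\dot Bw'^2. \tag{2.2}$$
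In particular, a slice on which $\dot B=0$ is totally geodesic.

**Proposition 2.1.**

(i) Where $B$ is locally constant, each sectional curvature equals $-h^{-1}d^2h(\zeta,\zeta)$ for some vector $\zeta$ tangent to the slice, of length at most $1$.

(ii) Where $h=h_0(w)$, the metric is the product of the flat plane $\mathbb C$ and the surface $N$ with metric $h_0^2dt^2+B^2dw^2$. The curvature of $N$ is
$$K=-\frac{h_0h_0''+B\ddot B}{h_0^2B^2}. \tag{2.3}$$

*Proof.* In case (i), take the coframe formed by $h\,dt$ and the differentials of Euclidean coordinates $r_j$ on the slices. The only nonzero connection forms are $\pm h_{r_j}dt$. Hence the only nonzero curvature forms are $\pm\sum_lh_{r_jr_l}\,dr_l\wedge dt$, which gives (i). Formula (2.3) is the usual one for an orthogonal metric on a surface. ∎

**Proposition 2.2.** Let $\gamma$ be a geodesic with $t'>0$ on an interval $T$. On $T$, write the normal field $Y$ as a multiple of $\gamma'$ plus a field $Z=(U,W)$ tangent to the slices. Then the contribution of $T$ to $I(Y)$ is
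$$\int_TQ\,ds+\big[B\dot B\,t'W^2\big]_{\partial T}, \tag{2.4}$$
where, with $\ell:=dh(Z)/h$ and for every $\alpha\in[0,1]$,
$$Q\ge a^2\Big(\frac{d^2h(Z,Z)}h+\frac\alpha2\big(|U'|^2+B^2W'^2\big)-\alpha\ell^2\Big). \tag{2.5}$$
In particular, $Q\ge0$ wherever $d^2h\ge0$.

*Proof.* Parametrize $\gamma$ by $t$ and consider the variation $(u,w)+\varrho Z$. Its length is $\int|\mathbf v|\,dt$, where $\mathbf v=(h,\dot u,B\dot w)$. At $\varrho=0$ we have $\mathbf n:=\mathbf v/|\mathbf v|=(a,u',Bw')$. The second derivative of the length is
$$\int\Big(\mathbf n\cdot\mathbf v_{\varrho\varrho}+\frac{|\mathbf n\wedge\mathbf v_\varrho|^2}{|\mathbf v|}\Big)dt=\int Q\,ds,\qquad Q:=\frac{a^2}{h}d^2h(Z,Z)+\big|\mathbf n\wedge(a\ell,U',BW')\big|^2.$$
Since $\nabla_\varrho\partial_\varrho=-B\dot Bh^{-2}W^2\partial_t$, the second variation formula gives (2.4).

The components of the wedge product that involve the first coordinate contribute $a^2|(U',BW')-\ell(u',Bw')|^2$ to $Q$. Since $|(u',Bw')|\le1$, this gives (2.5). ∎

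## 3. A particular family of metrics

The construction depends on parameters chosen in this order:

- a small absolute constant $\theta\in(0,1/100]$;
- a small $\varepsilon\in(0,1/100]$;
- large integers $m_k$, $k\ge1$, with $m_{k+1}\ge2m_k$, which play the role of rates.

Positive constants $C$ and $c_j$ may depend on $\theta$, but not on $\varepsilon$, $k$, the rates or the geodesic. Constants $C_k$ may also depend on $k$ and $\varepsilon$. A term $o(1)$ tends to $0$ as $m_k\to\infty$ with $k$ and $\varepsilon$ fixed, uniformly in everything else. When $k$ is fixed, we often omit it.

### 3.1. The limit transition

Let $\nu_k:=2^{-k}\varepsilon/6$ and $\xi_0:=\varepsilon/2$. Define recursively
$$\eta_k:=\frac{\xi_{k-1}+\nu_k}{(\pi-\nu_k)\cos\nu_k},\qquad \xi_k:=\eta_k(\pi+\nu_k)\cos\nu_k+\nu_k.$$
By induction, $0<\xi_k-\xi_{k-1}\le3\nu_k$, $\xi_k\le\varepsilon$ and $0<\eta_k<\varepsilon$. Hence there is $\mu_k>0$ such that $\eta_k=\varepsilon\sin\nu_k\,(\mu_k^2+\sin^2\nu_k)^{-1/2}$.

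For $q=(x,w)\in\mathbb C\times\mathbb R$, put
$$\rho(\zeta):=\sqrt{\mu^2+|\zeta|^2},\qquad c_\pm(w):=\cos\nu+e^{i(\pi\pm\nu)w},\qquad G_\pm(q):=\varepsilon\rho\big(x-c_\pm(w)\big).$$
These functions $G_\pm$ are invariant under $\iota(x,w):=(\bar x,-w)$. At $q_*:=(0,1)$ we have $x-c_\pm(w)=\pm i\sin\nu$, and therefore
$$\nabla\big(G_-+\tfrac\nu2w^2\big)(q_*)=(-i\eta_k,-\xi_{k-1}),\qquad \nabla\big(G_++\tfrac\nu2w^2\big)(q_*)=(i\eta_k,\xi_k). \tag{3.1}$$
On a vector $(X,W)$, with $V_\pm:=X-c_\pm'(w)W$, we have
$$d^2G_\pm\ge\varepsilon\,d^2\rho(V_\pm,V_\pm)-10\varepsilon W^2,\qquad d^2\rho(V,V)\ge\mu^2\rho^{-3}|V|^2. \tag{3.2}$$

In the limit of infinite rate, each layer produces a jump in the Riccati equation. The next result is the strict inequality for the two jumps together.

**Proposition 3.1.** Assume that $\nabla_xG_-(x,w_-)+\nabla_xG_+(x,w_+)=0$. Then the following quadratic form in $(X,W_-,W_+)$ is positive definite:
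$$\sum_\pm\Big(d^2G_\pm(x,w_\pm)\big[(X,W_\pm)\big]+\nu W_\pm^2\Big)+10\varepsilon(W_+-W_-)^2. \tag{3.3}$$

*Proof.* Put $\psi_\pm:=(\pi\pm\nu)w_\pm$ and $\psi:=(\psi_+-\psi_-)/2$. Write $x-\cos\nu=e^{i(\psi_++\psi_-)/2}\zeta$. Then
$$G_-(x,w_-)+G_+(x,w_+)=\varepsilon\big(\rho(\zeta-e^{-i\psi})+\rho(\zeta-e^{i\psi})\big).$$
Since $\rho$ is convex and $|\nabla\rho|\le1$, the Hessian of this function in the variables $(\zeta,\psi_-,\psi_+)$ is at least $-2\varepsilon\,d\psi^2$.

The change of variables is nonlinear only in the component $\zeta$, and the $\zeta$-gradient vanishes at the given point. So the same bound holds in the original variables. There,
$$2\,d\psi^2=\tfrac12\big(\pi(W_+-W_-)+\nu(W_++W_-)\big)^2\le\pi^2(W_+-W_-)^2+2\nu^2(W_-^2+W_+^2).$$
Hence (3.3) is at least $\frac\nu2(W_-^2+W_+^2)$. If $W_-=W_+=0$ and $X\ne0$, it is positive because $d^2\rho$ is positive definite. ∎

### 3.2. The profile $B$ and a prescribed curve

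Let $1\le B_-\le B_+/4$. A *ramp* is a monotone function on a compact interval which joins the constants $B_-$ and $B_+$ smoothly, has $\dot B\ne0$ in the interior, and satisfies
$$|\dot B|\le\theta,\qquad |B\ddot B|\le\theta,\qquad \int\frac{dt}{B^2}\le\frac C{B_-},\qquad \ddot B\ge0\ \text{ where }B\le B_+/2,$$
with the interval of length at most $CB_+$. To obtain one, take a line of small slope and round off its two corners at the scales $B_-$ and $B_+$.

The $k$-th *block* is an interval $\{\tau\le2m^{11}\}$, where $\tau:=|t-t_k|$ and $m=m_k$. We set $B(t_k)=1$. On both sides of $t_k$, $B$ grows along a ramp up to $m^6$, and it equals $m^6$ on the rest of the block. For large $m$, these two ramps lie in $\{\tau\le m^7/4\}$. Consecutive blocks are joined by a ramp from $m_k^6$ to $m_{k+1}^6$, which determines $t_{k+1}$ from $t_k$. To the left of the first block, $B=m_1^6$.

In the $k$-th block we use the variables
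$$x:=u/m^4,\qquad y:=u/m^6,\qquad q:=(x,w),\qquad z:=(y,w).$$
Its two *layers* are $S_\pm:=\{m^7\le\pm(t-t_k)\le2m^7\}$. Fix a smooth $\chi\ge0$, supported in $[1,2]$ and with integral $1$, and put $\chi_\pm(t):=m^{-7}\chi(\pm(t-t_k)/m^7)$.

We now define functions $\xi(t)$ and $\sigma(t)$. They are locally constant outside the layers, and on each layer their derivatives are constant multiples of $\chi_\pm$. In the $k$-th block, the pair $(\xi,\sigma)$ equals:

- $(\xi_{k-1},\sigma_{k-1})$ before $S_-$;
- $(0,-\eta_k/m_k^4)$ between the layers;
- $(\xi_k,\sigma_k)$ after $S_+$.

The numbers $\sigma_k$ are chosen below. With $\Lambda:=(1-\xi^2/B^2)^{-1/2}$, consider the curve $(t,u(t),w(t))$ given by
$$\dot w=\xi\Lambda/B^2,\qquad \dot u=i\sigma\Lambda,\qquad w(+\infty)=1. \tag{3.4}$$

Since $\xi$ vanishes on the inner ramps of each block,
$$0\le1-w\le C\sum_{j\ge k}\big(m_j^{-1}+m_j^{-6}\big)\le C/m_k\qquad\text{on the $k$-th block}. \tag{3.5}$$
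Hence $w(t_0)=0$ for a time $t_0$ to the left of the first block.

We require $u(t_k)=0$ for all $k\ge0$. The condition $\int_{t_{k-1}}^{t_k}\sigma\Lambda\,dt=0$ is a linear equation for $\sigma_{k-1}$. The coefficient of $\sigma_{k-1}$ is at least $m_k^{11}$, and the other terms are $O(m_k^3)$. Therefore
$$|\sigma_{k-1}|+|\sigma_k|\le Cm_k^{-8},\qquad |u|\le Cm_k^3\ \text{ on the $k$-th block}. \tag{3.6}$$
In particular, the coordinates $q(t)$ of the curve satisfy $q(t)=q_*+O(1/m)$ on the block.

### 3.3. The function $h$

Fix a smooth $\varphi$ which vanishes on $(-\infty,0]$, with $\varphi''$ nondecreasing, positive on $(0,\infty)$, and equal to $1/100$ on $[1,\infty)$. Then $\varphi(r)\le r^2/200$ and $\varphi'(r)\le r\varphi''(r)$ for $r\ge0$.

For $b\in\{2,5,10\}$, the function $\Phi_b(z):=\varphi(|z|-b)$ is convex and has bounded Hessian. Its gradient is a nonnegative multiple of $z$. For an absolute constant $c_0>0$,
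$$\begin{gathered}d^2\Phi_b\ge c_0\,\mathrm{Id}\quad\text{and}\quad|\nabla\Phi_b|\ge c_0|z|\qquad\text{if }|z|\ge b+1,\\ (d\Phi_b)^2\le C\,d^2\Phi_b\qquad\text{if }|z|\le14.\end{gathered}\tag{3.7}$$
The same holds with the scalar $w$ in place of $z$.

Let $\beta(t)\in[0,1]$ be smooth, with total variation $4$, equal to $1$ for $m^7\le\tau\le m^{11}$, and supported in $\{m^7/2\le\tau\le3m^{11}/2\}$. Outside the blocks we put $h:=h_0(w):=1+\Phi_5(w)$. In the $k$-th block we put
$$h:=h_0(w)+\beta(t)\Phi_{10}(z)+\sum_\pm\chi_\pm(t)\big(P_\pm+E_\pm\big),\qquad P_\pm:=G_\pm(q)+\tfrac\nu2w^2+\Phi_2(z). \tag{3.8}$$

The corrections $E_\pm$ will make (3.4) a geodesic. If $h=1$ along this curve, its length element is $\mathcal L=\Lambda\sqrt{1+\sigma^2}$, and its momentum conjugate to $q$ is
$$p=\frac{(im^4\sigma,\ \xi)}{\sqrt{1+\sigma^2}}.$$
The Euler–Lagrange equation is then $\mathcal L\dot p=\nabla_qh$.

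On $S_\pm$ we have $\mathcal L\dot p=\chi_\pm F_\pm$, where $F_\pm$ is a smooth function of $\xi$ and $m^4\sigma$. By (3.1) and (3.6), $F_\pm=\nabla P_\pm(q_*)+O(m^{-4})$. Therefore
$$e_\pm(t):=F_\pm(t)-\nabla P_\pm(q(t))=o(1).$$
Fix a smooth cutoff $\vartheta$, equal to $1$ near $0$ and supported in the ball of radius $1/2$. Define
$$D_\pm(t,q):=\vartheta(q-q(t))\;e_\pm(t)\cdot(q-q(t)),$$
$$E_\pm(t,q):=-P_\pm(q(t))+D_\pm(t,q)+D_\pm(t,\iota q).$$
The derivatives $dE_\pm$ and $d^2E_\pm$ vanish outside $\{|x|\le1,\ |w|\le2\}$. In the variables $q$,
$$|dE_\pm|+|d^2E_\pm|=o(1),\qquad |E_\pm|+m^7|\partial_tE_\pm|\le C_k. \tag{3.9}$$
The last bound holds because $\xi$, $m^4\sigma$ and $q(t)$ have $t$-derivatives of size $O(m^{-7})$. In particular, $h\ge1/2$ when the rates are large. From now on, $g$ is the metric (2.1) given by these $B$ and $h$.

**Proposition 3.2.** The map $(t,u,w)\mapsto(t,\bar u,-w)$ is an isometry of $g$, and the curve (3.4) is a geodesic for $t\ge t_0$.

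*Proof.* Every term of (3.8) is invariant under this map. By (3.5) and (3.6), the curve satisfies $0\le w\le1$, and $|z|<2$ in each block. Outside the layers, $h=1$ near the curve and $p$ is locally constant. On $S_\pm$, the definition of $E_\pm$ gives $h=1$ and $\nabla_qh=\chi_\pm F_\pm$ along the curve. So the Euler–Lagrange equation holds everywhere. ∎

### 3.4. Some convexity properties

Let $\mathcal N_k:=\{t\in S_-\cup S_+,\ |z|<3\}$, and call $\{|w|\le7\}$ the *tube*.

**Proposition 3.3.** Fix $\delta>0$. If $\varepsilon$ is small and the rates are large, then:

(i) $d^2h\ge0$ outside the sets $\mathcal N_k$.

(ii) The sectional curvature lies in $[-1,\delta]$, and it is nonpositive outside the tube.

(iii) $wh_w\ge0$ if $|w|\ge3$. In the $k$-th block, $u\cdot\nabla_uh\ge0$ if $|x|\ge3$. Moreover, $z\cdot\nabla_zh\ge0$ outside $\mathcal N_k$, and $z\cdot\nabla_zh\ge-o(1)$ on $\mathcal N_k$.

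(iv) Each geodesic lies in the tube during a closed, possibly empty, interval of parameters. In the $k$-th block, $|u|$ is a convex function of $s$ where $|x|\ge3$, and $|z|$ is a convex function of $s$ where $B=m^6$ and $|z|\ge3$.

*Proof.* (i) Outside $\mathcal N_k$, the only term of (3.8) that may fail to be convex is $\chi_\pm G_\pm$. By (3.2) and (3.7), $G_\pm+\Phi_2$ is convex on $|z|\ge3$ as soon as $10\varepsilon\le c_0$.

(ii) On the support of $\beta$, the function $B$ is locally constant, and the Hessian of $h$ in the metric of the slices is at most $C_km^{-12}$. So Proposition 2.1(i) and point (i) give the assertions there.

Elsewhere we use (2.3), which gives $|K|\le1/100+\theta$. If $K>0$, then $\ddot B<0$, so $B\ge m_1^6/2$ and $K\le4m_1^{-12}$. For $|w|\ge7$ we have $h_0h_0''\ge1/100\ge\theta$, so $K\le0$.

(iii) Since $|c_\pm|\le2$, $|c_\pm'|\le4$ and $\zeta\cdot\nabla\rho(\zeta)\ge0$, we have
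$$w\,\partial_wG_\pm\ge-4\varepsilon|w|,\qquad z\cdot\nabla_zG_\pm\ge-\varepsilon(2+4|z|),\qquad x\cdot\nabla_xG_\pm\ge0\ \text{ if }|x|\ge3.$$
For $|z|\ge3$ and small $\varepsilon$, the two negative terms are dominated by the corresponding terms of $\Phi_2$, by (3.7). On $\mathcal N_k$, use (3.9) and $\chi_\pm\le Cm^{-7}$.

(iv) By (iii) and (2.2), $B^2w'$ is nondecreasing while $w>7$ and nonincreasing while $w<-7$. So a geodesic that leaves the tube does not return. The other assertions also follow from (iii) and (2.2), because $(u,Bw)$ are Euclidean coordinates on the slices when $B$ is constant. ∎

## 4. Absence of conjugate points for large rates

Call a geodesic *longitudinal* if, at all its points in the tube, $t'>0$, and $|Bw'|\le a$ whenever $\dot B\ne0$. The $k$-th *box* is
$$\mathcal B_k:=\{\tau\le m^{11},\ |y|\le12,\ |w|\le7\}.$$
It contains $\mathcal N_k$. By Proposition 3.3(iv), a longitudinal geodesic lies in $\mathcal B_k$ during an interval $J_k$.

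The next result transfers the strict inequality of Proposition 3.1 to finite rates. It is proved in Appendix A.

**Proposition 4.1.** Fix $\theta$, and let $\varepsilon$ be small enough. If each $m_k$ is large enough, then $\int_{J_k}Q\,ds\ge0$ for every $k$, every longitudinal geodesic and every field $Z$.

**Theorem 4.2.** If $\theta$ is small enough, and $\varepsilon$ and the rates satisfy Propositions 3.3 and 4.1, then $\lambda^*(\gamma)\le0$ for every geodesic $\gamma$ of $g$.

*Proof.* The condition $\lambda^*\le0$ is closed, so we may assume that $\gamma$ is not contained in a slice. Let $T$ be the interval during which $\gamma$ lies in the tube. Outside $T$, the integrand of $I(Y)$ is nonnegative by Proposition 3.3(ii). All constants in this proof are absolute.

**Step 1. The contribution of the exterior near a ramp.** Let $\dot B(t_*)\ne0$ and $B_*:=B(t_*)$. The interval $|t-t_*|\le50B_*$ does not meet the support of any $\beta$. Over it, $g$ is the product of Proposition 2.1(ii), and $|B/B_*-1|\le50\theta$.

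In this region $\gamma$ projects to a geodesic of $N$ with constant speed $v_0$. This speed is positive, since otherwise $\gamma$ would lie in a slice. Let $r$ be the arc length of the projection, and let $f$ be the component of $Y$ along its unit normal in $N$. The integrand of $I(Y)$ is at least $v_0(f_r^2-Kf^2)\,dr$. For small $\theta$, (2.3) gives
$$K\le\frac{2\theta}{B_*^2},\qquad\text{and}\qquad K\le-\frac1{200B_*^2}\ \text{ if }7\le|w|\le8.$$

Let $s_e$ be an endpoint of $T$ with $|t(s_e)-t_*|\le40B_*$. The adjacent exterior piece of $r$-length $B_*/2$ lies in $\{7\le|w|\le8\}$. Hence its contribution to $I(Y)$ is at least
$$c\,v_0\,f(s_e)^2/B_* \tag{4.1}$$
for an absolute constant $c>0$.

**Step 2. Geodesics that cross a ramp sideways.** Assume that $\dot B\ne0$ and $|Bw'|\ge|a|$ at some point of $T$, with $t$-coordinate $t_*$. At this point, $|h_0^2t_r|\le1.02/\sqrt2$.

By (2.2), $|(h_0^2t_r)_r|\le\theta/B$. So, for small $\theta$, we have $|h_0t_r|\le3/4$, and hence $|Bw_r|\ge3/5$, on the part of $T$ within $r$-distance $40B_*$ of this point. It follows that the whole of $T$ has $r$-length at most $25B_*$.

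For an endpoint $s_e$ of $T$, we then have
$$\int_TKf^2\,dr\le C\theta\Big(\frac{f(s_e)^2}{B_*}+\int_Tf_r^2\,dr\Big).$$
Together with (4.1), this gives $I(Y)\ge0$ when $\theta$ is small.

**Step 3. The remaining geodesics.** Now $|Bw'|<|a|$ at all points of $T$ where $\dot B\ne0$. At the other points of $T$ we have $t'\ne0$, because their slices are totally geodesic. So $\gamma$ is longitudinal, after reversing its orientation if necessary.

We apply Proposition 2.2. By Proposition 3.3(i), $Q\ge0$ outside the intervals $J_k$. By Proposition 4.1, $\int_TQ\,ds\ge0$.

The boundary term of (2.4) at an endpoint $s_e$ vanishes unless $\dot B\ne0$ there. In that case, take $t_*=t(s_e)$. Then $t'\le v_0$ and $|f|=B|W|a/v_0\ge B|W|/\sqrt2$. So the boundary term has modulus at most $2\theta v_0f(s_e)^2/B_*$, and (4.1) absorbs it for small $\theta$. Hence $I(Y)\ge0$. ∎

## 5. Failure of the divergence property

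**Theorem 5.1.** Let $n\ge4$ and $\delta>0$. There is a complete $C^\infty$ Riemannian metric on $\mathbb R^n$ such that:

(i) it has no conjugate points;

(ii) its sectional curvature lies in $[-1,\delta]$;

(iii) there are two distinct unit speed geodesics with $\gamma_1(0)=\gamma_2(0)$ and
$$\liminf_{s\to\infty}d\big(\gamma_1(s),\gamma_2(s)\big)\le2.$$

*Proof.* For $n=4$, take the metric $g$ of Theorem 4.2. That theorem gives (i), and Proposition 3.3(ii) gives (ii).

Let $\gamma_1$ be the curve (3.4), parametrized by arc length from $t=t_0$. Let $\gamma_2$ be its image under the isometry of Proposition 3.2. Both geodesics start at $(t_0,0,0)$, and they are distinct because $\dot w(t_0)>0$.

They reach the slice $t=t_k$ at the same parameter $s_k$, and $s_k\to\infty$. Their positions there are $(t_k,0,\pm w(t_k))$, with $0<w(t_k)\le1$. Since $B(t_k)=1$, the coordinate segment joining these points has length at most $2$. This proves (iii).

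For $n>4$, take the product with $\mathbb R^{n-4}$. ∎

**Remarks 5.2.**

1. Under a lower curvature bound and in the absence of conjugate points, each nontrivial Jacobi field that vanishes at a point tends to infinity in norm (see [8]). In the example, this growth is not uniform over the directions at $\gamma_1(0)$. Otherwise, the radial projections of the segments above to the unit sphere at that point would have lengths tending to $0$. But they join $\gamma_1'(0)$ to $\gamma_2'(0)$.

2. The Busemann functions of $\gamma_1$ and $\gamma_2$ satisfy $|b_1-b_2|\le2$. Their difference is not constant, since their gradients at $\gamma_1(0)$ differ.

3. The theorem disproves (1.1). It does not assert that the two rays remain at bounded distance between the necks.

## Appendix A. The estimate in one block

We prove Proposition 4.1. Fix $k$ and write $J:=J_k$. If $\gamma$ does not meet $\mathcal N_k$, then $Q\ge0$ on $J$, so we assume that it does. In the box, for large $m$,
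$$|z|\le14,\qquad \tfrac12\le h\le2,\qquad \int\sup_{u,w}|h_t|\,dt\le C,$$
by (3.8) and (3.9).

**Step 1. The geometry of $J$.** Consider a subinterval of $J$ on which $B=m^6$ and $t$ increases by $\Delta$. The function $f:=B^2|z|^2/2$ satisfies $|f'|\le14B$. By (2.2) and Proposition 3.3(iii), $f''\ge1-a^2-o(1)$. Since $2t'\ge a^2$, we get $f''+2t'\ge1/2$. Hence
$$\text{the length of the subinterval is at most }56m^6+4\Delta. \tag{A.1}$$

Where $B$ is constant, $(\log(ha))'=t'h_t/h$. On a ramp, $|u'|$ is constant, so $a^2+B^2w'^2$ is constant; this quantity lies between $a^2$ and $2a^2$. Therefore
$$\max_Ja\le C\min_Ja. \tag{A.2}$$

Suppose that $J$ meets a ramp. Since it also meets a layer, it contains a subinterval as in (A.1) with $\Delta\ge m^7/2$. So $t'\ge1/5$ somewhere, and (A.2) gives $ds\le C\,dt$ on $J$. Whether or not $J$ meets a ramp, we conclude that
$$\int_J\frac{ds}{B^2}\le C,\qquad \operatorname{length}\big(J\cap\{\tau\le2m^7\}\big)\le Cm^7,\qquad \int_J\chi_\pm\,ds\le C. \tag{A.3}$$

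**Step 2. A pointwise inequality.** Put $X:=U/m^4$, and define
$$H:=\Phi_5(w)+\beta\Phi_{10}(z)+(\chi_-+\chi_+)\Phi_2(z),\qquad N_\pm:=\varepsilon\,d^2\rho(V_\pm,V_\pm)+W^2,$$
$$\kappa:=\mathbf 1_{|w|\ge6}+\beta\,\mathbf 1_{|z|\ge11}+(\chi_-+\chi_+)\mathbf 1_{|z|\ge3}.$$
By (3.7), $d^2H(Z,Z)\ge c_0\kappa W^2$ and $dH(Z)^2\le C\,d^2H(Z,Z)$.

In the box, $|x|\le12m^2$. So (3.2) gives
$$dG_\pm(Z)^2\le|V_\pm|^2\le C_km^6N_\pm.$$
On the support of $dE_\pm$ we have $|X|^2+W^2\le C_kN_\pm$. Since $\chi_\pm\le Cm^{-7}$, it follows from (3.9) that
$$\ell^2\le C\,d^2H(Z,Z)+o(1)\sum_\pm\chi_\pm N_\pm,\qquad |d^2E_\pm(Z,Z)|\le o(1)N_\pm.$$

Taking a small constant $\alpha$ in (2.5), we obtain
$$Q\ge c_1a^2\big(|U'|^2+B^2W'^2+\kappa W^2\big)+\frac{a^2}h\sum_\pm\chi_\pm\big(d^2G_\pm(Z,Z)+\nu W^2-o(1)N_\pm\big). \tag{A.4}$$
By (3.2), each of the last brackets is at least $-11\varepsilon W^2$ for large $m$.

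**Step 3. Geodesics that gain convexity.** Assume that $\int_J\kappa\,ds\ge1/2$. By (A.3) and the Cauchy–Schwarz inequality,
$$\max_JW^2\le C\int_J\big(B^2W'^2+\kappa W^2\big)\,ds.$$
The negative part of (A.4) has integral at most $C\varepsilon\max_Ja^2\,\max_JW^2$. By (A.2), $\int_JQ\,ds\ge0$ if $\varepsilon$ is small.

From now on, $\int_J\kappa\,ds<1/2$. Since $\gamma$ meets $\mathcal N_k$, this has three consequences on $J$:

- (a) $\gamma$ does not reach $|w|=7$;
- (b) $\gamma$ does not cross $\{11\le|y|\le12\}$ while $\beta=1$;
- (c) if $\gamma$ traverses a layer, then it meets $\mathcal N_k$ in that layer.

Indeed, a crossing of $\{6\le|w|\le7\}$ or of $\{11\le|y|\le12\}$ has length at least $1$. Also, $\int\chi_\pm\,ds\ge1/2$ across a layer.

**Step 4. The remaining geodesics follow the limit transition.** Assume that $\gamma$ meets $\mathcal N_k$ in $S_-$; the other case is symmetric. By (a) and (b), going backwards from that point, $\gamma$ stays in the box until $\tau=m^{11}$. Let $s_-$ be the parameter at which $t=t_k-2m^7$. The part of $J$ before $s_-$ has length at least $m^{11}/2$.

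Between $s_-$ and the point in $\mathcal N_k$ we have $|z|\le4$. Otherwise, by convexity and (A.3), $|z|$ would grow backwards at a rate at least $1/(Cm^7)$. It would then exceed $14$ before $\tau=m^{11}$.

Before $s_-$, and while $|z|\le5$, we have $h=1$. So, going backwards, $z$ moves along a straight line with speed $v:=|z'(s_-)|$. If $v>0$, it reaches $|z|=5$ within length $9/v$, with radial speed at least $3v/5$. By convexity, it reaches $|z|=14$ within a further length $15/v$. Hence $v\le48m^{-11}$, which gives
$$|m^8x'(s_-)|\le48/m,\qquad |B^2w'(s_-)|\le48m. \tag{A.5}$$

We now go forwards from $s_-$. By (2.2),
$$(m^8x')'=\frac{a^2}{h}\nabla_xh. \tag{A.6}$$
While $|y|\le7$ and $|w|\le7$, the term $\Phi_{10}$ vanishes and $|\nabla_xh|\le C(\chi_-+\chi_+)$. So (A.3) and (A.5) give $|m^8x'|\le C$. It follows that
$$x=x_*+O(1/m),\qquad x_*:=x(s_-),$$
on $J\cap\{\tau\le2m^7\}$. In particular, $|y|$ remains below $5$ there.

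By (a), $\gamma$ therefore traverses $S_+$ inside the box. By (c), it meets $\mathcal N_k$ there. The argument leading to (A.5), with time reversed, then gives the same bounds at the parameter $s_+$ at which $t=t_k+2m^7$.

In the layers, $|h_w|\le C\chi_\pm$ while $|w|\le5$. Hence $|B^2w'|\le Cm$ there, and $w=w_\pm+O(m^{-4})$ on $S_\pm$ for some $|w_\pm|\le3$. Consequently $a=1-o(1)$ in the layers, and
$$\int_J\frac{a^2}h\chi_\pm\,ds=\int a\chi_\pm\,dt=1+o(1).$$

We integrate (A.6) from $s_-$ to $s_+$. We use (A.5) at both ends, together with (3.9), the bound $|\nabla_x\Phi_2|\le Cm^{-2}$ and the uniform continuity of $\nabla G_\pm$. The result is
$$\nabla_xG_-(x_*,w_-)+\nabla_xG_+(x_*,w_+)=o(1).$$
The modulus of the left side tends to $2\varepsilon$ as $|x_*|\to\infty$, uniformly in $w_\pm$. So $|x_*|\le C_k$.

Thus $(x_*,w_-,w_+)$ is $o(1)$-close to the compact set of triples with $|w_\pm|\le3$ that satisfy the hypothesis of Proposition 3.1. By compactness, for large $m$ the form (3.3) at $(x_*,w_-,w_+)$ is at least
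$$C_k^{-1}\big(|X|^2+W_-^2+W_+^2\big). \tag{A.7}$$

**Step 5. Conclusion.** Put
$$\mathcal K:=\int_J\big(|U'|^2+B^2W'^2\big)\,ds,\qquad X_*:=X(s_-),\qquad W_\pm:=W(s_\pm).$$
By (A.3) and the Cauchy–Schwarz inequality:

- $|X-X_*|^2\le C\mathcal K/m$ on $[s_-,s_+]$;
- $|W-W_\pm|^2\le C\mathcal K/m^5$ on $S_\pm$;
- $(W_+-W_-)^2\le C\mathcal K$.

By Step 4 and (A.2), $a\ge1/C$ on $J$. Integrating (A.4), we obtain
$$\int_JQ\,ds\ge c_2\mathcal K+\sum_\pm\Big(d^2G_\pm(x_*,w_\pm)\big[(X_*,W_\pm)\big]+\nu W_\pm^2\Big)-o(1)\big(\mathcal K+|X_*|^2+W_-^2+W_+^2\big).$$

Choose $\varepsilon$ so small that $10\varepsilon(W_+-W_-)^2\le c_2\mathcal K/2$. This choice does not depend on $k$. Then (A.7) gives
$$\int_JQ\,ds\ge\Big(\frac{c_2}2-o(1)\Big)\mathcal K+\big(C_k^{-1}-o(1)\big)\big(|X_*|^2+W_-^2+W_+^2\big).$$
The right side is nonnegative when $m_k$ is large enough. ∎
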